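\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,url}
\usepackage[utf8]{inputenc}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\K}{\mathbb K}
\newcommand{\Gm}{\mathbb G_{\mathrm m}}
\newcommand{\Qb}{\bar\Q}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\td}{\mathrm{td}}
\newcommand{\ab}{\mathrm{ab}}
\newcommand{\height}{\mathrm h}
\newcommand{\bn}{\mathbf n}
\newcommand{\bm}{\mathbf m}
\newcommand{\bG}{\mathbf G}
\newcommand{\bH}{\mathbf H}
\newcommand{\bM}{\mathbf M}
\newcommand{\bN}{\mathbf N}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cX}{\mathcal X}
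\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\gp}{\mathfrak p}
\newcommand{\gf}{\mathfrak f}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}

\title{Fewnomials, abelian numbers and the André--Oort conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that, on every Shimura variety, the André--Oort theorem holds uniformly for subvarieties given by equations with a bounded number of terms, whatever their degrees and heights. In particular, only finitely many special values of a given modular function are roots of rational polynomials with~$k$ terms. The main new tool is an analogue of the Brownawell--Masser theorem for numbers lying in abelian extensions.
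\end{abstract}

{\footnotesize\tableofcontents}

\section{Introduction}

A \textit{$k$-nomial} is a non-zero polynomial, in any number of variables, with at most~$k$ terms. Riffaut~\cite{Ri19} conjectured that no singular modulus of degree at least~$3$ is a root of a trinomial over~$\Q$. Bilu, Luca and Pizarro-Madariaga~\cite{BLP} deduced this from the GRH, and proved unconditionally that there are at most finitely many exceptions.

Riffaut came to his conjecture by studying equations such as $Ax^m+By^n=C$ in singular moduli $x,y$, with unknown exponents. The general question behind it is the following.

\begin{problem}
Does the André--Oort conjecture hold uniformly for subvarieties defined by equations with a bounded number of terms, when neither the degrees nor the heights of the equations are bounded?
\end{problem}

We answer this in the affirmative for all Shimura varieties. Let~$S$ be a connected Shimura variety, $U\subset S$ a non-empty Zariski open subset, and $f_1,\dots,f_n$ regular functions on~$U$, all defined over~$\Qb$. We call $Z\subset U$ a \textit{$(k,e)$-sparse set} if it is the common zero set of at most~$k$ functions $F(f_1,\dots,f_n)$, where the~$F$ are $k$-nomials over one number field of degree at most~$e$. A special subvariety~$Y$ of~$S$ \textit{belongs to}~$Z$ if $\varnothing\ne Y\cap U\subset Z$. It is \textit{maximal in}~$Z$ if it is maximal with this property.

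The following is proved in Sections~\ref{sisol} and~\ref{spos}.

\begin{theorem}
\label{thao}
Given $S,U,f_1,\dots,f_n,k$ and~$e$, only finitely many special subvarieties of~$S$ are maximal in some $(k,e)$-sparse set.
\end{theorem}

A function is constant on every special subvariety where it satisfies a non-trivial equation in one variable. Hence the case $n=1$ gives the finiteness form of Riffaut's conjecture for every modular function and every number of terms.

\begin{corollary}
Let~$f$ be a rational function on~$S$ over~$\Qb$, and let $k,e$ be given. Among the values of~$f$ at the special points where it is regular, only finitely many are roots of $k$-nomials over number fields of degree at most~$e$.
\end{corollary}

This applies, for instance, to Igusa invariants, to Hilbert modular functions, and to functions on compact Shimura varieties, where no $q$-expansion is available.

Theorem~\ref{thao} rests on a Diophantine result which does not mention Shimura varieties. Its simplest case says that a root of a fewnomial cannot at once be abelian, have small height and have large degree, unless a root of unity is responsible.

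\begin{theorem}
\label{throot}
Given~$k$ and~$e$, there exists~$c$ with the following property. Let~$E$ be a number field of degree at most~$e$, and let $x\in E^\ab$ be a root of a $k$-nomial over~$E$. Then $x=\zeta y$, where~$\zeta$ is a root of unity and
$$
[\Q(y):\Q]\le (2+\height(x))^c .
$$
\end{theorem}

The roots of $t^m-t-1$ show that the hypothesis $x\in E^\ab$ cannot be dropped. Here is the general statement; both are proved in Section~\ref{sab}.

\begin{theorem}
\label{thsum}
Given $n,k,e$, there exists~$c$ with the following property. Let~$E$ be a number field of degree at most~$e$ and let $H\ge2$. Let $x_1,\dots,x_n\in E^\ab$ be non-zero and of height at most~$H$, and let $a_1,\dots,a_k$ be non-zero algebraic numbers of degree at most~$H$. Assume that
$$
a_1x^{\bn_1}+\dots+a_kx^{\bn_k}=0\qquad(\bn_j\in\Z^n),
$$
and that no proper subsum vanishes. Then there exist $\lambda_1,\dots,\lambda_n\in\Z^n$ and $\bm_1,\dots,\bm_k\in\Z^n$, all of norm at most~$H^c$, such that
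\begin{enumerate}
\item each $x^{\lambda_l}$ is a root of unity times a number of degree at most~$H^c$;
\item $\bn_j-\bn_1-\bm_j\in\Z\lambda_1+\dots+\Z\lambda_n$ for every~$j$.
\end{enumerate}
\end{theorem}

The bounds depend neither on the degrees of the~$x_i$ nor on the heights of the~$a_j$. This is an arithmetic counterpart of the theorem of Brownawell--Masser~\cite{BM86} and Voloch~\cite{Vo85} on vanishing sums in function fields. Roots of unity and numbers of small degree play the role of constants.

For a single set~$Z$, Theorem~\ref{thao} is the André--Oort conjecture, proved by Pila, Shankar and Tsimerman~\cite{PST}. We use their height bound, and do not claim a new proof of their theorem. The earlier results closest to ours concern $Y(1)^n$. Pila \cite[Theorem~13.2]{Pi11} proved uniformity in the coefficients when the degree is bounded. Pila and Tsimerman~\cite{PT17} treated multiplicative relations with arbitrary exponents. For $a_1x_1^m+\dots+a_nx_n^m=b$, Fowler~\cite{Fo26} recently obtained effective bounds which are independent either of the heights of the coefficients or of~$m$.

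Our constants are not explicit. In particular, we do not exclude the finitely many possible exceptions to Riffaut's original conjecture.

\paragraph{Plan of the article.}
In Section~\ref{scurve} we count the zeros of a fewnomial on a $p$-adic curve near the point~$1$. For the line this is due to Lenstra~\cite{Le99}. We combine Khovanskii's use of Rolle's theorem~\cite{Kh91} with slope estimates on annuli in the spirit of~\cite{KRZ}.

In Section~\ref{snear} we show that a fewnomial relation at a point of small height which is $p$-adically near~$1$ holds on a whole variety of small degree. The method is that of Bombieri--Pila~\cite{BP89} and Heath-Brown~\cite{HB02}, run with Siegel's lemma. In Section~\ref{spow} we deduce that large powers of such numbers behave as algebraically independent elements.

In Section~\ref{sab} we pass from numbers near~$1$ to abelian numbers. The dichotomy between Frobenius and inertia used there comes from Amoroso--Dvornicich~\cite{AD00} and Amoroso--Zannier~\cite{AZ10}. It works at one fixed prime, however this prime splits or ramifies, and this is why no GRH is needed.

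Section~\ref{sgen} collects facts about special points. In Section~\ref{sisol} we treat isolated special points by the Pila--Zannier strategy. In Section~\ref{spos} we finish the proof of Theorem~\ref{thao}, adapting an argument of Ullmo~\cite{Ul14} and Daw--Ren~\cite{DR18}.

\subsection{Some general conventions}

We write $\height(\cdot)$ for the absolute logarithmic height, $E^\ab$ for the maximal abelian extension of~$E$, and~$\mu$ for the group of roots of unity. For $\bn\in\Z^n$ we put $x^\bn=x_1^{n_1}\cdots x_n^{n_n}$; vectors carry the sup-norm. On tori, $k$-nomials may have negative exponents. The degree of a subvariety of~$\Gm^N$ is the sum of the degrees of the geometric components of its closure in~$\mathbb P^N$.

For a prime~$p$ we normalize $\ord_p(p)=1$ and $|p|=1/p$, and we put
$$
\cB(R)=\{X\in\Gm^N(\C_p):\ \ord_p(X_i-1)\ge1/R\text{ for all }i\}.
$$
In Sections~\ref{scurve} and~\ref{snear} the letter~$c$ denotes positive constants depending only on $p,N,k$, not necessarily the same at each occurrence.

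\section{Zeros of fewnomials on $p$-adic curves}
\label{scurve}

In this section we prove the following.

\begin{proposition}
\label{pcurve}
Let $C\subset\Gm^N$ be an irreducible curve of degree~$D$ over~$\C_p$, let~$F$ be a $k$-nomial over~$\C_p$ not vanishing identically on~$C$, and let $R\ge2$. Then~$F$ has at most $(DR)^c$ zeros on $C\cap\cB(R)$.
\end{proposition}

\subsection{Rolle's theorem on an annulus}

For a non-zero analytic function $\ph=\sum a_\nu t^\nu$ on the annulus $0<\log|t|<\lambda$, put
$$
g_\ph(x)=\max_\nu(\log|a_\nu|+\nu x)\qquad(0<x<\lambda),
$$
and let $s_\ph(x)$ be the right derivative of~$g_\ph$. The function~$g_\ph$ is convex, and $g_{\ph\psi}=g_\ph+g_\psi$.

\begin{lemma}
\label{lrolle}
Let~$z$ be an analytic function on the annulus such that~$z$ and~$dz$ have no zeros, and $s_z$ is a constant $m\in[1,D]$. Put $\theta=z\,d/dz$. Then for non-constant~$\ph$ and $0<x<x+\eta<\lambda$ we have
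$$
s_\ph(x)\le\max\{0,\ 2s_{\theta\ph}(x+\eta)+D\eta^{-2}\}.
$$
\end{lemma}

\begin{proof}
Assume that $s=s_\ph(x)>0$. Since $|s|_p\ge1/s$, we have
$$
g_{t\ph'}(x)\le g_\ph(x),\qquad g_{t\ph'}(x+\eta)\ge g_\ph(x)+s\eta-\log s .
$$
Similarly $0\le g_z-g_{tz'}\le\log D$. As $\theta\ph=(z/tz')\,t\ph'$, we obtain
$$
g_{\theta\ph}(x+\eta)-g_{\theta\ph}(x)\ge s\eta-\log(sD).
$$
By convexity, $s_{\theta\ph}(x+\eta)\ge s-\sqrt{sD}/\eta\ge s/2-D/(2\eta^2)$.
\end{proof}

\subsection{Proof of Proposition~\ref{pcurve}}

We work on the smooth projective model of~$C$, whose genus is at most~$D^2$. Put $z_i=X_i-1$, omitting the indices for which this function is zero. The functions $X_i,z_i$ have degree at most~$D$.

For each non-constant $z=z_i$ we define a chain of functions, with $\theta=z\,d/dz$. Put $\ph_1=F$. Suppose that $\ph_l\ne0$ is written as $\sum b_jX^{\bn_j}$, with non-zero rational functions~$b_j$. Let~$\beta_l$ be one of these terms. If $\ph_l/\beta_l$ is constant we stop; otherwise we put $\ph_{l+1}=\theta(\ph_l/\beta_l)$. Since
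$$
\theta(bX^\bn)=\Bigl(\theta b+b\sum_in_i\frac{\theta X_i}{X_i}\Bigr)X^\bn ,
$$
the function $\ph_{l+1}$ has the same shape, with fewer terms. So the chain has length at most~$k$. The poles of the expression in parentheses are bounded independently of~$\bn$. Hence all the coefficients~$b_j$ occurring in the chains have degree at most $(2D)^c$.

Let~$\Sigma$ be a set of at least~$3$ and at most $(2D)^c$ points, containing the zeros and poles of all these coefficients, of the $X_i$ and~$z_i$, and of the non-zero~$dz_i$. We use the stable reduction theorem and the slope formula, see \cite[Sections~4 and~5]{BPR}. The curve marked by~$\Sigma$ has a skeleton with at most $(2D)^c$ vertices and edges. Each open edge is the skeleton of an annulus or punctured disc which avoids~$\Sigma$. On an edge each $\log|z_i|$ is affine, with integer slope of absolute value at most~$D$. On each disc outside the skeleton it is constant.

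Put $\psi=\max_i\log|z_i|$. After dividing each edge into at most~$N$ parts, we may assume that on every edge~$\psi$ coincides with one $\log|z_i|$. The interval $(-R^{-1}\log p,0)$ contains an interval $(\alpha,\beta)$ of length at least $(DR)^{-c}$ free from values of~$\psi$ at vertices. Then the set $\alpha<\psi<\beta$ is a disjoint union of at most $(2D)^c$ annuli. On each of them there is a parameter~$t$ with
$$
0<\log|t|<\lambda,\qquad \psi=\log|z_i|=\alpha+m\log|t|,\qquad 1\le m\le D,
$$
for some~$i$, where $\lambda=(\beta-\alpha)/m\ge(DR)^{-c}$.

Wherever $\psi<0$ we have $|X_1|=\dots=|X_N|=1$. In particular, $F$ has no poles in the region $\psi\le\alpha+(\beta-\alpha)/4$, which contains $C\cap\cB(R)$. By the slope formula, the number of zeros of~$F$ in this region is the sum of the slopes $s_F(\lambda/4)$ over our annuli.

Fix one annulus and take the chain attached to its~$z_i$. Monomials have absolute value~$1$ on the annulus, whatever their exponents. Hence~$\beta_l$ has no zeros or poles there, and $|s_{\beta_l}|\le(2D)^c$. Lemma~\ref{lrolle} with $\eta=\lambda/(2k)$ gives
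$$
s_{\ph_l}(x)\le(DR)^c+2\max\{0,s_{\ph_{l+1}}(x+\eta)\}.
$$
The last member of the chain is a constant multiple of its~$\beta_l$. Descending induction now gives $s_F(\lambda/4)\le(DR)^c$. \qed

\section{Points near $1$ on a fewnomial hypersurface}
\label{snear}

Fix an embedding $\Qb\subset\Qb_p$.

\begin{proposition}
\label{pnear}
Let $R\ge2$ be an integer and~$K$ a number field of degree at most~$R$. Let $P\in\Gm^N(\Qb)$ have coordinates of height at most~$R$. Assume that a proportion at least $1/R$ of the conjugates of~$P$ over~$K$ lie in~$\cB(R)$. If a $k$-nomial~$F$ over~$K$ vanishes at~$P$, then it vanishes on a $K$-irreducible variety $V\ni P$ of degree at most~$R^c$.
\end{proposition}

We need a lemma.

\begin{lemma}
\label{lhilb}
Let~$\cO$ be the ring of integers of a finite extension of~$\Q_p$. Let $W\subset\mathbb A^N$ be a closed subvariety of pure dimension $w<N$ over this field, and let~$B$ be the image of $\cO[Z_1,\dots,Z_N]$ in its coordinate ring. Let $\Delta\ge1$ be an integer. Assume that for every affine subspace~$L$ of codimension~$w$ over~$\Qb_p$, the set $W\cap L$ has at most~$\Delta$ isolated points in the closed unit ball. Then the $\cO$-module $B/(Z_1,\dots,Z_N)^t$ is generated by $(2\Delta)^Nt^w$ elements.
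\end{lemma}

\begin{proof}
By Nakayama's lemma it suffices to bound the dimension of $\bar B/(Z)^t$, where $\bar B=B\otimes\bar\F_p$. By flatness we may replace~$\cO$ by the valuation ring of~$\Qb_p$.

The reduction of the projective closure of~$W$ has dimension~$w$. After a linear change of coordinates over~$\cO$, we may therefore assume that no $w+1$ of the~$Z_i$ have a common zero on the part at infinity of this reduction. Let~$J$ be a set of $w+1$ indices. Then the projection $\pi_J:W\to\mathbb A^{w+1}$ is finite, and it maps points outside the unit ball to points outside the unit ball. Its image is a hypersurface $G_J=0$, with~$G_J$ square-free and of Gauss norm~$1$.

Choose a line $s\mapsto a+bs$ over~$\cO$ so that $\bar G_J(\bar a+\bar bs)$ has degree $\deg\bar G_J$ and $G_J(a+bs)$ has no multiple roots. This is possible because residue classes are Zariski dense. Then $G_J(a+bs)$ has $\deg\bar G_J$ distinct roots with $|s|\le1$. They lift to distinct points of the unit ball in the finite set $\pi_J^{-1}(\text{line})$. Hence $\deg\bar G_J\le\Delta$.

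Order monomials by degree and then lexicographically. Since $\bar G_J=0$ in~$\bar B$, the space $\bar B/(Z)^t$ is spanned by the monomials of degree less than~$t$ that are not divisible by the least monomial of any~$\bar G_J$. In such a monomial at most~$w$ exponents reach~$\Delta$. There are at most $2^N\Delta^Nt^w$ of them.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pnear}]
Let $V\ni P$ be $K$-irreducible, of dimension~$m$ and degree~$D$, and assume that~$F$ does not vanish on~$V$. We will find a polynomial~$A$ over~$\Z$ of degree at most $(DR)^c$ which vanishes at~$P$ but not on~$V$. We may then replace~$V$ by a $K$-component of $V\cap\{A=0\}$ through~$P$. Starting from~$\Gm^N$, we reach the required variety in at most~$N$ steps.

Since $F(P)=0$, we have $m\ge1$, and $V\cap\{F=0\}$ has pure dimension $m-1$. Let $\varpi=p^{1/(2R)}$, and let~$\cO$ be the ring of integers of $\Q_pK(\varpi)$, a field of degree at most~$2R^2$ over~$\Q_p$. Substitute $X_i=1+\varpi Z_i$, and let~$W$ be the closure of $V\cap\{F=0\}$ in the $Z$-space. The unit ball corresponds to $\cB(2R)$.

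If~$L$ has codimension $m-1$, then the isolated points of $W\cap L$ in this ball lie on one-dimensional components of $V\cap L$ on which~$F$ is not identically zero. The degrees of these components add up to at most~$D$. By Proposition~\ref{pcurve}, Lemma~\ref{lhilb} applies with $\Delta\le(DR)^c$.

Let~$M$ be a positive integer, and put $T=5mR^3M$ and $t=2RT$. The ring $B'=B/((Z)^t,p^T)$ satisfies
$$
\log\#B'\le2R^2T(2\Delta)^Nt^{m-1}\log p\le(DR)^cM^m .
$$
We may assume that $X_1,\dots,X_m$ are algebraically independent on~$V$. There are at least $\exp(M^{m+1})$ polynomials in these variables with partial degrees less than~$M$ and integer coefficients in $[0,\exp M]$. For a suitable $M\le(DR)^c$, two of them have the same image in~$B'$. Their difference~$A$ does not vanish on~$V$, and
$$
\height(A(P))\le M+m\log M+mMR\le3mMR .
$$

At a conjugate $P'\in\cB(R)$ of~$P$ over~$K$ we have $\ord_pZ_i\ge1/(2R)$. As $P'\in W$, it follows that $\ord_pA(P')\ge T$. These conjugates account for a proportion at least $R^{-2}$ of the embeddings of $K(P)$ into~$\Qb_p$. If $A(P)\ne0$, the product formula gives
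$$
\height(A(P))\ge R^{-2}T\log p>3mMR ,
$$
a contradiction. Thus $A(P)=0$.
\end{proof}

\section{Independence of large powers}
\label{spow}

We will prove Theorem~\ref{thsum} by contradiction, and it is convenient to treat a sequence of counterexamples as one object. Fix a non-principal ultrafilter on the positive integers and a sequence $H_\nu\ge2$. In this section and the next, the objects considered are sequences indexed by~$\nu$, and assertions about them hold for almost all~$\nu$. We omit the index, and call an object \textit{fixed} if it does not depend on~$\nu$. The number of terms in a tuple or sum is always fixed.

\subsection{The defect}

Call a real number \textit{small} if its absolute value is at most~$H^c$ for a fixed~$c$. Let~$\Omega$ and~$\Z^*$ be the ultrapowers of~$\Qb$ and~$\Z$. Let $\Z_0\subset\Z^*$ be the ring of small integers and~$\Q_0$ its field of fractions. We use the following notation:
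\begin{itemize}
\item $\cS\subset\Omega$ is the field of elements of small height;
\item $\cC\subset\Omega$ is the field of elements of small degree;
\item $\cR=\mu\,\cC^\times$, where~$\mu$ now consists of all sequences of roots of unity;
\item $\K$ is the algebraic closure in~$\Omega$ of the compositum of~$\cC$ and~$\cS$.
\end{itemize}
The group $\cR\subset\K^\times$ is stable under raising to powers in~$\Z^*$ and under extracting roots of small order. The groups
$$
\cX=\cS^\times/(\cS^\times\cap\cR),\qquad\cA=\Z^*/\Z_0
$$
are $\Q_0$-vector spaces; for the second one use Euclidean division. We write~$\cX$ additively and denote the class of~$x$ by~$[x]$. There is a well-defined $\Q$-linear map
$$
\Phi:\cX\otimes_{\Q_0}\cA\to\Omega^\times/\K^\times,\qquad [x]\otimes n\mapsto x^n .
$$

For a finite-dimensional $\Q$-subspace $N\subset\cX\otimes\cA$, let $\td(N)$ be the transcendence degree over~$\K$ of the field generated by representatives of~$\Phi(N)$. Define the \textit{defect}
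$$
\delta(N)=\dim_\Q N-\td(N)\ge0 .
$$
The usual properties of transcendence degree give
\begin{gather}
\label{emono}
\delta(N)\le\delta(N')\le\delta(N)+\dim N'/N\qquad(N\subset N'),\\
\label{esuper}
\delta(N+N')+\delta(N\cap N')\ge\delta(N)+\delta(N').
\end{gather}
Sequences of automorphisms of~$\Qb$ act on all these objects and preserve~$\delta$.

Call a $\Q_0$-subspace $\cY\subset\cX$ \textit{good} if $\delta(N)=0$ for all $N\subset\cY\otimes\cA$. Equivalently, representatives of the $\Phi$-images of distinct elements of $\cY\otimes\cA$ are linearly independent over~$\K$. It is enough to check this independence over the ring generated by~$\cC$ and~$\cS$, because algebraic independence over this ring and over~$\K$ are the same. A subspace is good if all its finite-dimensional subspaces are.

\subsection{Numbers near $1$}

Let~$p$ be a fixed prime. We say that a tuple $u=(u_1,\dots,u_n)$ in~$\cS^\times$ is \textit{near~$1$} if, for some small~$R$, a proportion at least $1/R$ of the embeddings $\Q(u)\to\Qb_p$ take~$u$ into~$\cB(R)$.

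\begin{proposition}
\label{pgood}
If~$u$ is near~$1$, then $[u_1],\dots,[u_n]$ span a good subspace.
\end{proposition}

\begin{proof}
We may assume that $n\ge1$ and that the~$[u_i]$ are linearly independent. Suppose that $\sum_jb_ju^{\bn_j}=0$, where the~$\bn_j$ are distinct in~$\cA^n$ and
$$
b_j=\sum_lc_{jl}s_l\ne0\qquad(c_{jl}\in\cC,\ s_l\in\cS).
$$
Put $v_l=1+p^Ts_l$. The proportion of embeddings with $\ord_p(s_l)<1-T$ is at most $\height(s_l)/((T-1)\log p)$. So for a suitable small integer~$T$ the point $P=(u,v)$ is near~$1$. Write $b_j=B_j(v)$, where~$B_j$ is a polynomial of degree at most~$1$ over the field $K=\Q(c_{jl})$ of small degree.

For some embedding of~$K$ into~$\Qb_p$, the hypotheses of Proposition~\ref{pnear} hold with a small~$R$. Hence
\begin{equation}
\label{erel}
\sum_jB_jX^{\bn_j}=0
\end{equation}
on a $K$-variety of small degree through~$P$, where~$X$ denotes the first~$n$ coordinates. Let~$V$ be a geometric component of this variety containing~$P$. It is defined over a field of small degree. If $X^\lambda$ is constant on~$V$, then $u^\lambda\in\cC$. Therefore~$X^\lambda$ is non-constant on~$V$ for every small $\lambda\ne0$; in particular, $\dim V\ge1$.

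Let $C\subset V$ be a very general linear section over~$\C$ of dimension~$1$. It is an irreducible curve of small degree and genus. No~$B_j$ vanishes identically on it, and the monomials that are non-constant on~$V$ remain so on~$C$. The map $\lambda\mapsto\mathrm{div}(X^\lambda|_C)$ is given by an integer matrix with~$n$ columns and small entries. A non-trivial kernel would contain a small non-zero vector, so this map is injective. By Cramer's rule, $\lambda$ is small whenever $X^\lambda|_C$ has small degree.

Now we use the theorem of \cite{BM86,Vo85}. Let~$k$ rational functions on a complex curve of genus~$g$ have sum zero, with no vanishing proper subsum, and let their zeros and poles lie in a set~$\Sigma$. Then their ratios have degree at most $k^2(\#\Sigma+2g)$. We apply this to a minimal vanishing subsum of~\eqref{erel} on~$C$. The set~$\Sigma$ of zeros and poles of the~$X_i$ and~$B_j$ has small cardinality. Hence $X^{\bn_j-\bn_{j'}}$ has small degree for some $j\ne j'$. Then $\bn_j-\bn_{j'}$ is small, a contradiction.
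\end{proof}

\section{Abelian numbers}
\label{sab}

Let~$E$ be a (sequence of) number fields of degree at most a fixed~$e$, and let $G=\Gal(E^\ab/E)$. Let $\cX^\ab\subset\cX$ be the span of the classes of the non-zero elements of $\cS\cap E^\ab$. The group~$G$ acts on $\cX^\ab\otimes\cA$ and preserves the defect. In this section we prove the following.

\begin{theorem}
\label{thgood}
The space $\cX^\ab$ is good.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thsum} (assuming Theorem~\ref{thgood})]
Suppose that for each~$\nu$ there is a counterexample with $c=\nu$, and pass to the ultrapower. Put $\xi_j=\sum_i[x_i]\otimes n_{ji}$. Since $a_j\in\K$, Theorem~\ref{thgood} shows that the terms with a given value of~$\xi_j$ add up to zero. No proper subsum vanishes, so all the~$\xi_j$ are equal.

Choose $\lambda_1,\dots,\lambda_n\in\Z_0^n$ spanning the kernel of the map $\Q_0^n\to\cX$ defined by the~$[x_i]$. Then $x^{\lambda_l}\in\cR$, and the kernel of $\cA^n\to\cX\otimes\cA$ is $\sum_l\cA\lambda_l$. Hence $\bn_j-\bn_1$ lies in $\sum_l\Z^*\lambda_l+\Z_0^n$. So the conclusion of the theorem holds with a fixed~$c$ for almost all~$\nu$, a contradiction.
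\end{proof}

\begin{proof}[Proof of Theorem~\ref{throot}]
We may assume that $x\ne0$. Apply Theorem~\ref{thsum} with $n=1$ and $H=e+1+\height(x)$ to a minimal vanishing subsum. If $\lambda_1\ne0$, we extract a root of order~$|\lambda_1|$. If $\lambda_1=0$, then~$x$ is a root of a non-zero polynomial over~$E$ of degree at most~$2H^c$.
\end{proof}

\subsection{Radicals}

We use the following observation twice. Let~$\sigma$ and~$\tau$ be commuting automorphisms of a field containing $x\ne0$. Then
\begin{equation}
\label{esah}
\tau x=\zeta x\ \text{ and }\ \sigma\zeta=\zeta^b\quad\Longrightarrow\quad\tau\text{ fixes }\sigma x/x^b .
\end{equation}
The next lemma is a form of Schinzel's theorem on abelian binomials~\cite{Sc77}.

\begin{lemma}
\label{lrad}
Let~$K$ be a number field, and let $x\in K^\ab$ satisfy $x^M\in K^\times$ for some $M\ge1$. Then $x^w\in\mu K^\times$ for some $w\le2[K:\Q]^2$.
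\end{lemma}

\begin{proof}
Let $w\ge1$ be minimal with $x^w\in\mu K^\times$; it divides~$M$. Let $\sigma\in\Gal(K^\ab/K)$ act on the $M$th roots of unity as the $b$th power. By~\eqref{esah} we have $\sigma x/x^b\in K$. Hence $x^{b-1}\in\mu K^\times$, and $b\equiv1\bmod w$. Thus~$K$ contains the $w$th roots of unity, which gives the bound.
\end{proof}

\begin{lemma}
\label{linj}
For $g\in G$ and a fixed integer $a\ge2$, the operator $g-a$ is injective on~$\cX^\ab$.
\end{lemma}

\begin{proof}
Every element of~$\cX^\ab$ has a non-zero multiple of the form~$[x]$ with $x\in E^\ab$. Assume that $gx/x^a=\zeta\gamma$, with $\zeta\in\mu$ and $\gamma\in\cC$. Then $K=E(\gamma)$ is a subfield of~$E^\ab$ of small degree. For $\tau\in\Gal(E^\ab/K)$ put $v=\tau x/x$. Since~$G$ is abelian, $gv/v^a\in\mu$. Hence $\height(v)=a\,\height(v)$ and $v\in\mu$. So a power of~$x$ lies in~$K$, and Lemma~\ref{lrad} gives $x\in\cR$.
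\end{proof}

\subsection{The descent}

A \textit{circuit} is a finite-dimensional $\Q$-subspace of $\cX^\ab\otimes\cA$ which has positive defect, while its proper subspaces have defect~$0$.

\begin{lemma}
\label{ldesc}
Let $g\in G$, let $a\ge1$ be a fixed integer, and let $\cY\subset\cX^\ab$ be a $g$-stable subspace such that $(g-a)\cY$ is good.
\begin{enumerate}
\item If $a\ge2$, then~$\cY$ is good.
\item Assume that $a=1$ and that~$g^p$ acts trivially on~$\cY$, for a fixed prime~$p$. Then~$g$ acts trivially on every circuit $N\subset\cY\otimes\cA$ with $(\dim N)^2<p-1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $N\subset\cY\otimes\cA$ be a circuit of dimension~$r$, and put $M=\sum_{i\ge0}g^iN$. We have $M=N+(g-a)M$, so $(g-a)M$ has codimension at most~$r$ in~$M$. Its finite-dimensional subspaces have defect~$0$. By~\eqref{emono}, every finite-dimensional subspace of~$M$ has defect at most~$r$.

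Each $g^iN$ is a circuit. If it is not contained in $M'=N+\dots+g^{i-1}N$, then $\delta(M'\cap g^iN)=0$, and~\eqref{esuper} gives $\delta(M'+g^iN)>\delta(M')$. This can happen at most~$r$ times, counting $i=0$. Hence $\dim M\le r^2$.

If $a\ge2$, then $g-a$ is injective on~$M$ by Lemma~\ref{linj}. So $N\subset M=(g-a)M$ has defect~$0$, which is absurd. Thus $\cY\otimes\cA$ contains no circuit. For the second assertion, note that a non-trivial representation of $\Z/p\Z$ over~$\Q$ has dimension at least $p-1$.
\end{proof}

\subsection{Ramification}

Let~$p$ be a prime and $\gp\mid p$ a prime of~$E$, of norm $q\le p^e$. For $t\ge1$ let $G^t\subset G$ be the image of the local units $1+\gp^t\cO_\gp$ under the Artin map, and let~$L_t$ be its fixed field. The group~$G^t$ is a pro-$p$ subgroup of the inertia group. The absolute ramification index of~$L_t$ above~$\gp$ is at most~$eq^t$.

\begin{lemma}
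\label{lram}
Let $t\ge2$ and $\tau\in G^{t-1}$. Then $\tau^p\in G^t$, and the following hold.
\begin{enumerate}
\item For $y\in L_t^\times$ and every embedding $\iota:L_t\to\Qb_p$ inducing~$\gp$, we have $\ord_p(\iota(\tau y/y)-1)\ge1/(eq)$.
\item If $\gamma\in E^\ab$ has degree~$d$ over~$E$, and $p^t>p^{e+1}d^e$, then $\tau\gamma=\gamma$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first assertion is clear. By Lubin--Tate theory, $\iota(L_t)$ lies in $E_\gp^{\mathrm{nr}}(\omega)$, where~$\omega$ is a primitive $\gp^t$-division point, and~$\omega$ is a uniformizer of this field. The points $\tau\omega$ and~$\omega$ differ, in the formal group, by a $\gp$-division point. So, for the valuation normalized on~$E_\gp$, the element $\tau\omega/\omega-1$ has valuation at least
$$
\frac1{q-1}-\frac1{(q-1)q^{t-1}}\ge\frac1q .
$$
Since~$\tau$ fixes~$E_\gp^{\mathrm{nr}}$, the same bound holds for every non-zero element in place of~$\omega$. This proves item~1.

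In item~2 we have $t-1>e(\ord_p(d)+1)$. Hence every element of $1+\gp^{t-1}\cO_\gp$ is a $d$th power in~$E_\gp$. So~$\tau$ is a $d$th power in~$G$, and it fixes~$\gamma$.
\end{proof}

\subsection{Proof of Theorem~\ref{thgood}}

Assume that there is a circuit~$N$, and fix a prime $p>(\dim N)^2+1$. We may take~$q$ fixed as well.

Let $\cX_N$ be the span of the images of~$N$ under the maps $\mathrm{id}\otimes\ell$, where~$\ell$ runs over the $\Q_0$-linear forms on~$\cA$. It has finite dimension, and $N\subset\cX_N\otimes\cA$. An element of~$G$ acting trivially on~$N$ acts trivially on~$\cX_N$. Choose $x_1,\dots,x_n\in\cS\cap E^\ab$ whose classes form a basis of~$\cX_N$. Let~$\cY$ be the span of the classes of all their $G$-conjugates. It contains~$\cX_N$, so it is not good.

Let $t\ge1$ be minimal such that $\tau x_i/x_i\in\mu$ for all $\tau\in G^t$ and all~$i$. Then~$G^t$ acts trivially on~$\cY$. The roots of unity $\tau x_i/x_i$ have $p$-power order. Indeed, their prime-to-$p$ parts are fixed by inertia, and so define a continuous character of the pro-$p$ group~$G^t$.

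Put $a=2^{e!}$. The image of~$G$ in~$\Z_p^\times$ under the cyclotomic character has index at most~$e$. So some $g\in G$ acts on the roots of unity of $p$-power order as the $a$th power. By~\eqref{esah} the numbers $gx_i/x_i^a$ lie in~$L_t$. Therefore
$$
\cY'=(g-a)\cY
$$
is a $G$-stable space spanned by classes of elements of $\cS\cap L_t$. We consider two cases.

\subsubsection*{Case 1: $p^t$ is small}

The absolute ramification index~$\epsilon$ of~$L_t$ above~$\gp$ is small. Let $\sigma\in G$ be a Frobenius element at~$\gp$. As~$G$ is abelian, it is a Frobenius element for every place above~$\gp$.

Let $y_1,\dots,y_r\in\cS\cap L_t^\times$. A proportion at least $1/e$ of the embeddings $\iota:L_t\to\Qb_p$ induce~$\gp$. The~$y_i$ have small height, so for at least half of these embeddings all the integers $\ord_p\iota(y_i^\epsilon)$ are bounded by one small number. By the box principle there are small integers~$b_i$ and a small~$R$ such that, for a proportion at least $1/R$ of all embeddings, $\iota$ induces~$\gp$ and the numbers $y_i'=p^{-b_i}y_i^\epsilon$ become units. For these embeddings
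$$
u_i=\sigma y_i'/(y_i')^q\quad\text{satisfies}\quad\ord_p(\iota u_i-1)\ge1/\epsilon .
$$
Thus the tuple~$u$ is near~$1$, and $[u_i]=\epsilon(\sigma-q)[y_i]$. By Proposition~\ref{pgood}, the space $(\sigma-q)\cY'$ is good. Applying Lemma~\ref{ldesc} twice, we find that~$\cY'$ is good, and then that~$\cY$ is good. This is a contradiction.

\subsubsection*{Case 2: $p^t$ is not small}

Now $t\ge2$. By the minimality of~$t$, there exist $\tau\in G^{t-1}$ and~$i$ with $\tau x_i/x_i\notin\mu$.

By item~1 of Lemma~\ref{lram}, any tuple of numbers $\tau y/y$ with $y\in\cS\cap L_t^\times$ is near~$1$. Hence $(\tau-1)\cY'=(g-a)(\tau-1)\cY$ is good, by Proposition~\ref{pgood}. The first part of Lemma~\ref{ldesc} shows that $(\tau-1)\cY$ is good. Since $\tau^p\in G^t$, the second part shows that~$\tau$ acts trivially on~$N$, and hence on~$\cX_N$. Thus
$$
\tau x_i/x_i=\zeta\gamma\qquad(\zeta\in\mu,\ \gamma\in\cC\cap E^\ab).
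$$
As~$p^t$ is not small, item~2 of Lemma~\ref{lram} gives $\tau\gamma=\gamma$. It follows that $\tau^px_i/x_i\in\mu\gamma^p$. But $\tau^px_i/x_i\in\mu$. So $\gamma\in\mu$, contrary to the choice of~$\tau$. \qed

\section{Generalities on special points}
\label{sgen}

From now on we return to ordinary numbers. Let $S=\Gamma\backslash X$ be a connected component of a Shimura variety with group~$\bG$, and let $\pi:X\to S$ be the uniformization. In proving Theorem~\ref{thao} we may pass to a finite cover, so we assume that the level is neat. Let~$k_0$ be a number field containing the reflex field, over which $S,U$ and the~$f_i$ are defined. For a special point~$s$ put $d(s)=[k_0(s):k_0]$. Implied constants may depend on all the data of Theorem~\ref{thao}.

We use the following known results. Here $\cF\subset X$ is an open semi-algebraic fundamental set made of Siegel sets.

\begin{enumerate}
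\item[(A)] A special point is defined over an abelian extension of a number field of bounded degree. Conjugates over~$k_0$ of special subvarieties are special. Both facts belong to the theory of canonical models.

\item[(B)] For special $s\in U$ and every $\eps>0$ we have $\height(f_i(s))\ll_\eps d(s)^\eps$. The preimages of~$s$ in~$\cF$ are algebraic points of bounded degree and of multiplicative height $\ll d(s)^{O(1)}$. In particular, there are finitely many special points with bounded~$d(s)$.

Indeed, these estimates hold with the discriminant of~$s$ in place of~$d(s)$, by \cite[Theorem~1.2]{PST} and~\cite{DO16}. The discriminant is $\ll d(s)^{O(1)}$ by \cite[Theorem~1]{BSY} together with~\cite{PST}. These results are stated for adjoint groups, and carry over through the finite map to the adjoint Shimura variety.

\item[(C)] The restriction of~$\pi$ to~$\cF$ is definable in $\R_{\mathrm{an},\exp}$. For a closed subvariety $Z\subset S$, the maximal irreducible algebraic subsets of $\pi^{-1}(Z)$ are weakly special (Ax--Lindemann); see~\cite{KUY}. With \cite[Lemma~4.1]{PT13} it follows that every point of a connected semi-algebraic subset of $\pi^{-1}(Z)$ of positive dimension lies over a weakly special subvariety of~$Z$ of positive dimension.

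\item[(D)] In a member of a definable family, the number of algebraic points of bounded degree and multiplicative height at most~$T$ that lie on no connected semi-algebraic subset of positive dimension is $\ll_\eps T^\eps$, uniformly in the family; see \cite{PW06,Pi09}.

\item[(E)] (Ax--Schanuel for $S\times\Gm^N$, a special case of \cite{GK,Ch}.) Let~$A$ be an irreducible analytic germ in $X\times\C^N$, and let~$A'$ be its image under $(\pi,\exp)$. Let~$Y$ be the smallest weakly special subvariety of~$S$, and~$T$ the smallest coset of a subtorus, such that $A'\subset Y\times T$. Then
$$
\dim A^{\mathrm{Zar}}+\dim(A')^{\mathrm{Zar}}\ge\dim A+\dim Y+\dim T .
$$
\end{enumerate}

Recall also that a weakly special subvariety containing a special point is special. We need one more fact: special points generate few roots of unity.

\begin{lemma}
\label{lunity}
If~$s$ is special and~$\zeta$ is a root of unity of order~$m$, then $[k_0(s,\zeta):k_0(s)]\gg m^{1/2}$.
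\end{lemma}

\begin{proof}
Extensions of bounded degree do not matter, so we may assume that~$\bG$ is adjoint and non-trivial. The Mumford--Tate torus~$\mathbf T$ of~$s$ is then compact over~$\R$. Its splitting field~$L$ is a CM field of bounded degree, and complex conjugation acts as~$-1$ on its cocharacters. Hence the reciprocity map $r:\mathrm{Res}_{L/\Q}\Gm\to\mathbf T$ satisfies $r(a\bar a)=1$.

So for every idele~$a$ of~$L$, the Artin symbol of~$a\bar a$ fixes~$s$. It acts on~$\zeta$ as the square of the symbol of~$a$, because~$a$ and~$\bar a$ have the same norm. Therefore the image of $\Gal(L(s,\zeta)/L(s))$ in $\Gal(L(\zeta)/L)$ contains all squares. Their number is at least $\ph(m)/([L:\Q]\,2^{\omega(m)+1})\gg m^{1/2}$, where $\omega(m)$ is the number of primes dividing~$m$.
\end{proof}

Finally, we put sparse sets in a normal form. Let~$Y$ be maximal in a sparse set~$Z$, and let~$I$ be the set of indices~$i$ for which~$f_i$ is not identically zero on~$Y$. Remove from~$U$ the zeros of the~$f_i$ with $i\in I$, and add to~$Z$ the equations $f_i=0$ for $i\notin I$. Then~$Y$ is still maximal. There are finitely many~$I$, and~$U$ has a finite affine cover. So, after changing notation and enlarging~$k$ and~$k_0$, we may assume that~$U$ is affine, that the~$f_i$ are invertible on~$U$, and that
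\begin{equation}
\label{eZ}
Z=\Bigl\{s\in V:\ \sum_{j\in J}a_jf(s)^{\bn_j}=0\ \text{ for all }J\in\cJ\Bigr\}.
\end{equation}
Here $V\subset U$ is a fixed closed subvariety over~$k_0$, the family~$\cJ$ is a fixed partition of $\{1,\dots,k\}$ (with $k=0$ allowed), and the~$a_j$ are non-zero elements of a number field of degree at most~$e$.

\section{Isolated special points}
\label{sisol}

In this section we prove Theorem~\ref{thao} for special subvarieties of dimension~$0$.

\begin{proposition}
\label{pisol}
Only finitely many special points are maximal in some $(k,e)$-sparse set.
\end{proposition}

\begin{proof}
Let~$s$ be maximal in the set~\eqref{eZ}. By~(B) it suffices to bound $d=d(s)$. Put $x=f(s)$ and $H=e+1+\max\height(x_i)$, so that $H\ll_\eps d^\eps$.

Split each sum in~\eqref{eZ}, evaluated at~$s$, into minimal vanishing subsums. By~(A), Theorem~\ref{thsum} applies to each subsum $\sum_{j\in J'}a_jx^{\bn_j}$. It gives vectors $\lambda_1,\dots,\lambda_n$ and~$\bm_j$, of norm at most~$H^{O(1)}$, such that
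$$
\bn_j=\bn_{j_0}+\bm_j+\lambda'_j,\qquad\lambda'_j\in\sum_l\Z\lambda_l\qquad(j\in J'),
$$
where $j_0\in J'$ is one chosen index. Moreover $x^{\lambda_l}=\zeta\gamma$, with~$\gamma$ of degree at most~$H^{O(1)}$. Then~$\zeta$ has degree at most $H^{O(1)}$ over $k_0(s)$. By Lemma~\ref{lunity} its order is at most $H^{O(1)}$, and hence so is the degree of~$x^{\lambda_l}$.

Let $Z'\subset V$ be defined by the equations
$$
f^{\lambda_l}=x^{\lambda_l}\quad(1\le l\le n),\qquad\sum_{j\in J'}a_jx^{\lambda'_j}f^{\bm_j}=0,
$$
taken for all our subsums. We have $f^{\lambda'_j}=x^{\lambda'_j}$ on~$Z'$, so that $s\in Z'\subset Z$. Both~$Z'$ and~$Z$ are defined over the field~$K$ generated over~$k_0$ by the~$a_j$ and the~$x^{\lambda_l}$, whose degree is at most $H^{O(1)}$. Hence~$Z'$ contains $\gg d^{1/2}$ conjugates of~$s$ over~$K$.

Choose the arguments $\arg f_i$ in $[0,2\pi)$. On the set where the integral part of $\bm\cdot\arg f/(2\pi)$ equals~$b$, we have
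$$
f^\bm=\exp(\bm\cdot\log|f|)\,\exp\bigl(\sqrt{-1}\,(\bm\cdot\arg f-2\pi b)\bigr),
$$
and this is definable in $\R_{\mathrm{an},\exp}$ uniformly in the real parameters $\bm,b$. The equations of~$Z'$ involve boundedly many monomials, and for each of them~$b$ takes at most $H^{O(1)}$ values. Therefore $\cF\cap\pi^{-1}(Z')$ is a union of $H^{O(1)}\ll_\eps d^\eps$ members of one fixed definable family.

By~(B) and~(D), if~$d$ is large, then a preimage of some conjugate of~$s$ over~$K$ lies on a connected semi-algebraic subset of $\pi^{-1}(Z')$ of positive dimension. By~(C), this conjugate lies on a weakly special subvariety of positive dimension in the closure of~$Z'$. That subvariety is special and belongs to~$Z$. Conjugating back over~$K$, we see that~$s$ is not maximal in~$Z$.
\end{proof}

\section{Special subvarieties of positive dimension}
\label{spos}

In this section we finish the proof of Theorem~\ref{thao}. For $z\in X$ let~$h_z$ be the corresponding homomorphism from the Deligne torus to~$\bG_\R$. The weakly special subsets of~$X$ are the orbits $\bM(\R)^+z$, where~$\bM$ is a connected semisimple $\Q$-subgroup normalized by~$h_z$. We may and will assume that no $\Q$-simple factor of~$\bM$ is compact over~$\R$.

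\subsection{Equations with real exponents}

Let $z\in X$ with $\pi(z)\in V$, and let $y\in(\C^\times)^k$ and $\nu_1,\dots,\nu_k\in\R^n$. Near~$z$ define
$$
\ell(z')=\bigl(\log(f_i(\pi z')/f_i(\pi z))\bigr)_{1\le i\le n},\qquad\ell(z)=0 .
$$
Let $\cZ=\cZ(z,y,\nu)$ be the germ at~$z$ defined by
$$
\pi(z')\in V,\qquad\sum_{j\in J}y_j\exp(\nu_j\cdot\ell(z'))=0\quad(J\in\cJ).
$$
The germs of the sets $\pi^{-1}(Z)$, with~$Z$ as in~\eqref{eZ}, are of this form.

\begin{lemma}
\label{lreal}
Let $A\subset\cZ$ be a smooth algebraic germ at~$z$. Then there is a weakly special subset $\tilde A\supset A$ whose germ at~$z$ lies in~$\cZ$.
\end{lemma}

\begin{proof}
By~(C) the Zariski closure~$Y$ of $\pi(A)$ equals $\pi(\tilde A)$ for a weakly special subset $\tilde A\supset A$. Clearly $Y\cap U\subset V$. Let $T_0\subset\Gm^n$ be the smallest coset containing $f(Y\cap U)$, and let $r=\dim T_0$. Near~$z$ the map~$\ell$ takes~$\tilde A$ into the Lie algebra of the torus underlying~$T_0$. Hence
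$$
\Lambda=(\ell,\nu_1\cdot\ell,\dots,\nu_k\cdot\ell)
$$
takes~$\tilde A$ into a linear space $L_0\subset\C^{n+k}$ of dimension~$r$. Let $L\subset L_0$ be the span of $\Lambda(A)$. Put $\Theta=(f(\pi z),y)\exp\Lambda$, and let~$T$ be the smallest coset containing $\Theta(A)$. It contains $(f(\pi z),y)\exp L$ and projects onto~$T_0$. Write $\dim T=r+\kappa$, and put
$$
W=\{(s,t)\in(Y\cap U)\times T:\ (t_1,\dots,t_n)=f(s)\}.
$$
This variety is smooth over $Y\cap U$, with fibres of dimension~$\kappa$.

Let $W_0\subset W$ be the Zariski closure of $(\pi,\Theta)(A)$. Applying~(E) to a translate of the graph of $\Lambda|_A$, we obtain
$$
\dim A+\dim L+\dim W_0\ge\dim A+\dim Y+r+\kappa .
$$
It follows that $L=L_0$ and that~$W_0$ is a component of~$W$. Therefore $(\pi,\Theta)$ maps the germ of~$\tilde A$ into~$W$.

There are points of~$A$ arbitrarily near~$z$ lying over smooth points of~$Y$. At their images~$W$ is smooth, so it coincides locally with~$W_0$. By analytic continuation, the germ of~$\tilde A$ maps into~$W_0$. The sums $\sum_{j\in J}t_{n+j}$ vanish on~$W_0$, and the lemma follows.
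\end{proof}

\begin{proposition}
\label{pgeom}
There is a finite set of groups~$\bM$ such that every special subvariety maximal in a set~\eqref{eZ} is the image of a weakly special subset $\bM(\R)^+z$ with~$\bM$ in this set.
\end{proposition}

\begin{proof}
Consider the pairs $(z,\gf)$, where $z\in\cF$ and $\gf\subset\mathrm{Lie}\,\bG_\R$ is a semisimple subalgebra without compact factors, normalized by~$h_z$. They form a semi-algebraic set. The orbit $A(z,\gf)$ of~$z$ under the corresponding group is a smooth complex algebraic subset of~$X$. Its tangent space at~$z$, seen as the non-compact part of the Cartan decomposition, generates~$\gf$. Weakly special subsets through~$z$ are of this form, with~$\gf$ the sum of the non-compact factors of $\mathrm{Lie}\,\bM_\R$. In that case~$\bM$ is the smallest $\Q$-subgroup whose real Lie algebra contains~$\gf$.

Call~$\gf$ \textit{admissible} for $(z,y,\nu)$ if the germ of $A(z,\gf)$ at~$z$ lies in $\cZ(z,y,\nu)$. This condition involves exponentials only near~$0$, so it is definable. Hence the set~$\mathfrak F$ of those~$\gf$ which are maximal admissible for some $(z,y,\nu)$ is definable. By Lemma~\ref{lreal}, the orbit of a maximal admissible~$\gf$ is weakly special. So~$\mathfrak F$ is countable, and a countable definable set is finite.

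Now let~$Y$ be maximal in the set~\eqref{eZ}. Choose $z\in\cF$ over a point of $Y\cap U$, and write $Y=\pi(A(z,\gf))$. Then~$\gf$ is admissible for $y_j=a_jf(\pi z)^{\bn_j}$ and $\nu_j=\bn_j$. A maximal admissible algebra containing~$\gf$ gives a weakly special subvariety containing~$Y$. This subvariety is special and belongs to~$Z$, so it equals~$Y$. Comparing dimensions, we obtain $\gf\in\mathfrak F$.
\end{proof}

\subsection{Reduction to the fibres of a fibration}

Fix~$\bM$ from Proposition~\ref{pgeom}, and let~$\bN$ be the identity component of its normalizer, a reductive group. The points~$z$ for which~$h_z$ factors through~$\bN_\R$ form a semi-algebraic set. In it the $\bN(\R)^+$-orbits are open, by the rigidity of homomorphisms from tori. So there are finitely many orbits.

Fix one orbit. Let~$\bH$ be the smallest normal $\Q$-subgroup of~$\bN$ which contains~$\bM$ and through which the~$h_z$ of this orbit factor. Then the orbit is a connected component of a Shimura subdatum with group~$\bH$. It splits as $X_1\times X_2$, where the sets $X_1\times\{z_2\}$ are the $\bM(\R)^+$-orbits.

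The connected Shimura variety attached to~$\bH$, at a neat level, has a finite map to~$S$. The preimages of sparse sets are sparse, and maximal special subvarieties lift to maximal ones. So we may replace~$S$ by this variety. Let~$\Gamma_2$ be the group through which~$\Gamma$ acts on~$X_2$. Then
$$
\rho:S\to S_2=\Gamma_2\backslash X_2
$$
is a smooth morphism with connected fibres, and its vertical tangent bundle is defined over~$\Qb$. It remains to show that only finitely many special fibres of~$\rho$ are maximal in sets of the form~\eqref{eZ}.

\subsection{Proof of Theorem~\ref{thao}}

Let $Z^\sharp\subset U$ be the set of points at which the germ of the fibre of~$\rho$ lies in~$Z$. We claim that~$Z^\sharp$ is $(k',e)$-sparse with respect to a finite set of functions, where~$k'$ and these functions do not depend on~$Z$.

Choose finitely many vector fields~$\partial$ over~$\Qb$ generating the vertical tangent bundle on the affine variety~$U$. Extend them to the Noetherian ring $\cO(U)[y_j,\nu_{ji}]$ by
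$$
\partial\nu_{ji}=0,\qquad\partial y_j=y_j\sum_i\nu_{ji}\,\partial f_i/f_i .
$$
Consider the ideal generated by the equations of~$V$, the sums $\sum_{j\in J}y_j$, and all their iterated derivatives. It is generated by finitely many of these elements. The substitution $y_j=a_jf^{\bn_j}$, $\nu_j=\bn_j$ commutes with the derivations, so it turns these generators into equations for~$Z^\sharp$. Each equation is either fixed, or a linear combination over $\Q(a_1,\dots,a_k)$ of products $gf^{\bn_j}$, with~$g$ in a fixed finite subset of~$\cO(U)$. This proves the claim.

For a special point $z_1\in X_1$, let $S(z_1)$ be the image of $\{z_1\}\times X_2$ in~$S$. It is a special subvariety, and the map $S(z_1)\to S_2$ is finite and open. Special points are dense in~$X_1$, so the Zariski open sets $\rho(U\cap S(z_1))$ cover~$\rho(U)$. Hence finitely many of them do.

Let a special fibre~$Y$ be maximal in~$Z$. For one of these finitely many~$z_1$ there is a point $s\in Y\cap U\cap S(z_1)$. It is special, and it lies in $Z^\sharp\cap S(z_1)$. After adding equations of~$S(z_1)$ to our functions and enlarging~$k'$, the latter set is $(k',e)$-sparse.

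The point~$s$ is maximal in this set. Otherwise it would lie on a special subvariety~$Y'$ of positive dimension belonging to $Z^\sharp\cap S(z_1)$. Then $\rho^{-1}(\rho(Y'))$ would be a special subvariety belonging to~$Z$ and strictly containing~$Y$.

By Proposition~\ref{pisol} there are only finitely many possibilities for~$s$, and hence for $Y=\rho^{-1}(\rho(s))$. The theorem is proved. \qed

\end{document}
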